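\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\pa}{\partial}
\newcommand{\bU}{{\bf U}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bW}{{\bf W}}
\newcommand{\bN}{{\bf N}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\meas}{{\rm meas}}

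\begin{document}

\title{\bf KAM tori for the half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that the half-wave equation on the circle, with no mass and no external parameter, has linearly stable invariant tori of every finite dimension. They are deformations of the finite rank tori of the cubic Szeg\H o equation, most of which are shown to persist. As an application, for every real $s\ne0,1/2$ the cubic half-wave equation has quasi-periodic solutions whose $H^s$ norm oscillates periodically between an arbitrarily small and an arbitrarily large value. The main difficulty is that the normal spectrum of a Szeg\H o torus is a single frequency of infinite multiplicity, which is moreover resonant with the tangential ones. We diagonalize the linearized Szeg\H o equation by an explicit gauge transformation. We then run a Newton scheme which keeps the normal frequencies asymptotically constant, up to a one smoothing remainder.

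\tableofcontents

\section{Introduction}

The half-wave equation on the circle $\T:=\R/2\pi\Z$ reads
\begin{equation}\label{HW}
\ii\pa_tu=|D|u+f(|u|^2)u,\qquad D:=-\ii\pa_x .
\end{equation}
Here $f$ is real analytic near $0$, with $f(0)=0$ and $f'(0)\neq0$. The main examples are $f(y)=\pm y$. The equation is Hamiltonian for the symplectic form ${\rm Im}\la u,v\ra$, where $\la u,v\ra:=\frac1{2\pi}\int_\T u\bar v\,dx$.

Let $L^2_+$ be the space of $L^2$ functions without negative Fourier modes, and $\Pi$ the orthogonal projector onto it. On $L^2_+$ the linear flow of \eqref{HW} is a translation, so that all interactions between nonnegative modes are resonant. The normal form of order four is therefore not a function of the linear actions. On $L^2_+$ it is the cubic Szeg\H o equation
\begin{equation}\label{Sz}
\ii\pa_tv=\Pi(|v|^2v).
\end{equation}
G\'erard and Grellier proved that \eqref{Sz} is integrable and described its invariant tori \cite{GG1,GG2,GG4}. Fix $d\ge2$ and let
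$$
\Xi_d:=\{\om\in\R^d:\ \om_1>\dots>\om_d>0\},\qquad s_k:=\sqrt{\om_k},\qquad s_{d+1}:=0 .
$$
For $\om\in\Xi_d$ and $\theta\in\T^d$ define
\begin{equation}\label{formula}
{\cal C}(z):=\Big(\frac{s_{2k-1}e^{-\ii\theta_{2k-1}}-z\,s_{2k'}e^{-\ii\theta_{2k'}}}{s_{2k-1}^2-s_{2k'}^2}\Big)_{1\le k,k'\le\lceil d/2\rceil},
\qquad U_\om(\theta):=\sum_{k,k'}\big({\cal C}(1)^{-1}\big)_{kk'} .
\end{equation}
Let $\kappa:=(0,-1,0,-1,\dots)\in\Z^d$. Replacing $z=1$ by $z=e^{\ii x}$ amounts to replacing $\theta$ by $\theta+\kappa x$. The functions $U_\om(\theta-\om t+\kappa x)$ solve \eqref{Sz} and fill a $d$-dimensional torus. These are the generic finite rank solutions.

By \cite{GG3}, the Szeg\H o equation approximates solutions of size $\e$ of the cubic half-wave equation for times of order $\e^{-2}\log(1/\e)$. Our aim is to show that most of its finite rank tori survive for all time.

We call a $d$-dimensional invariant torus \emph{linearly stable} if the linearized equation along each of its orbits can be reduced to constant coefficients in the following way. The change of variables and its inverse are bounded on every $H^s$, uniformly in time. The reduced system is diagonal with imaginary eigenvalues, except for $d$ nilpotent $2\times2$ blocks which describe the variation of the $d$ frequencies.

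\begin{theorem}\label{thm1}
Let $d\ge2$ and let $\cO\subset\Xi_d$ be compact. There exist $\e_0,\s,a,C>0$ such that for any $0<\e\le\e_0$ the following holds, with $\delta:=f'(0)\e^2$. There is a measurable set $\cO_\e\subset\cO$ with
$$
\meas(\cO\setminus\cO_\e)\le C\e^a
$$
and a Lipschitz family of real analytic functions $V_\om:\T^d\to\C$, $\om\in\cO_\e$, with
$$
\sup_{|{\rm Im}\,\theta|_\infty\le\s}|V_\om(\theta)-U_\om(\theta)|\le C\e,
$$
such that for every $\theta\in\T^d$
\begin{equation}\label{sol}
u(t,x)=\e V_\om\big(\theta-(\kappa+\delta\om)t+\kappa x\big)
\end{equation}
solves \eqref{HW}. The components of $\kappa+\delta\om$ are rationally independent. The solutions \eqref{sol} fill an embedded $d$-dimensional torus, which is linearly stable.
\end{theorem}

On these tori the energy can move back and forth between very distant scales.

\begin{theorem}\label{thm2}
Let $f(y)=\pm y$, $s\in\R\setminus\{0,1/2\}$ and $0<c<K$. Then \eqref{HW} has a real analytic solution $u$, quasi-periodic with three frequencies, such that $t\mapsto\|u(t)\|_{H^s}$ is periodic and
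$$
\|u(0)\|_{H^s}<c,\qquad \max_{t\in\R}\|u(t)\|_{H^s}>K .
$$
\end{theorem}

The proof also gives tori of arbitrary size for perturbations of the Szeg\H o equation itself.

\begin{theorem}\label{thm3}
Let $h$ be an entire function, real on $\R$, and let $d,\cO$ be as above. There exist $\s,a,C>0$ such that the following holds for all real $\delta\neq0$ small enough. For $\om\in\cO$ outside a set of measure at most $C|\delta|^a$, the equation
$$
\ii\pa_tv=\Pi\big(|v|^2v+\delta\,h(|v|^2)v\big)
$$
has a linearly stable invariant torus, filled by solutions $V_\om(\theta-\om t+\kappa x)$, with $|V_\om-U_\om|\le C|\delta|^{1/2}$ for $|{\rm Im}\,\theta|_\infty\le\s$.
\end{theorem}

\noindent{\em Comments:}
\begin{enumerate}
\item The compact set $\cO$ is arbitrary. The profiles need not be close to any solution with finitely many Fourier modes, and their poles may be arbitrarily close to the unit circle.
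\item For $d=2$ the solutions \eqref{sol} are traveling waves, up to a phase. In general $d-2$ frequencies remain after factoring out translations and phase rotations.
\item The range of $s$ in Theorem \ref{thm2} is sharp. Conservation of mass and energy excludes the conclusion for $s=0$ and, when $c$ is small, for $s=1/2$.
\item The proof uses the invariance of \eqref{HW} under translations and phase rotations in an essential way. We make no claim about nonlinear stability, nor about the linear stability of the rescaled solutions in Theorem \ref{thm2}.
\end{enumerate}

\noindent{\em Outline of the proof of Theorem \ref{thm1}:}
We pass to the frame moving with speed one and to the slow time $\delta t$. Nonnegative modes then have linear frequency zero, and negative modes have frequencies $2|j|/\delta$. Averaging over these fast frequencies leaves the Szeg\H o equation.

Its linearization at $U_\om$ can be solved explicitly. The normal space is $FL^2_+$, where $F$ is a Blaschke product of degree $d$. On this space the equation is a pointwise phase rotation, which multiplication by $F$ reduces to constant coefficients. All normal frequencies turn out to be equal to
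$$
2Q,\qquad Q:=\om\cdot m,\qquad m:=(1,-1,1,-1,\dots)\in\Z^d .
$$
Hence both the first and the second Melnikov conditions fail identically in $\om$. A count of charge and momentum shows that the exactly resonant terms never occur in the construction.

One obstacle is left. To each Fourier index $\ell\in\Z^d$ correspond infinitely many divisors $\om\cdot\ell-\mu_j+\mu_{j-\kappa\cdot\ell}$, and there is no dispersion to make them large. A bound $\mu_j=2Q+O(\delta)$ does not allow one to estimate the set of excluded parameters.

Here we use the key idea of Berti, Kappeler and Montalto \cite{BKM}. They met this problem for the pairs $j,-j$ in perturbations of the defocusing NLS equation. They solved it by conjugating the linearized operator to constant coefficients up to a one smoothing remainder, with a gauge transformation as the last step. This gives an expansion of the perturbed frequencies up to $O(1/j)$. We propagate such an expansion along a Newton scheme: our normal frequencies are, in the slow time,
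\begin{equation}\label{expansion}
\mu_j=\delta^{-1}(|j|-j)+2Q+r^{\pm}+O(1/|j|),\qquad j\to\pm\infty .
\end{equation}
For each $\ell$, only polynomially many non-resonance conditions then have to be imposed.

\medskip
\noindent{\em Related results:}
Persistence of large finite dimensional tori of integrable PDEs goes back to Kuksin \cite{K} and Kappeler--P\"oschel \cite{KP}; see \cite{BKM,BKM2} for later developments. Among KAM theorems for equations with linearly growing frequencies, the closest to ours is that of Berti, Biasco and Procesi \cite{BBP} on a derivative wave equation. It requires a positive mass, which removes the nontrivial four-wave resonances. Yuan \cite{Y} treats normal frequencies which have a finite limit point but are distinct. For NLS without external parameters even infinite dimensional tori are now known \cite{BGR,BP}. There dispersion makes the quartic normal form a function of the linear actions.

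For the half-wave equation, the approximation by \eqref{Sz} and the resulting growth of Sobolev norms over finite times are studied in \cite{GG3,Po}. On the line, traveling waves were constructed in \cite{KLR} and turbulent two-solitons in \cite{GLPR}. Chen \cite{Ch} recently constructed infinite cascades for the defocusing cubic equation on the circle. To our knowledge, no quasi-periodic solution of \eqref{HW} other than relative equilibria was known, and no KAM theorem for the tori of \eqref{Sz}. Theorem \ref{thm2} may be compared with the one-time norm inflation of \cite{CKSTT} and with the quasi-periodic exchange of energy between a few modes of \cite{HP}, both for NLS.

Our matrices are a simple version of the T\"oplitz--Lipschitz matrices of Eliasson and Kuksin \cite{EK}; see also \cite{BBP}. Correcting a torus and its Floquet frame simultaneously, and using reversibility to cancel averages, are classical devices \cite{M,LGJV,LV}. The evolution law of the Blaschke product in Lemma \ref{lem:floquet} is a variant of one in \cite{GG1}.

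\medskip
\noindent{\em Organization:}
Section \ref{sec2} introduces the function spaces. In Section \ref{sec3} we set up the equations and diagonalize the linearized Szeg\H o equation. In Section \ref{sec4} we state the KAM theorem and deduce Theorem \ref{thm1}. The KAM theorem is proved in Sections \ref{sec5}--\ref{sec8}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec9}.

\medskip
\noindent{\em Notations:}
For $\ell\in\Z^d$ we set $|\ell|:=\sum_k|\ell_k|$, $\la\ell\ra:=1+|\ell|$ and $q(\ell):=\sum_k\ell_k$. Note that $|\kappa\cdot\ell|\le|\ell|$. The $H^s$ norm is defined with the weights $\max(1,|j|)^s$. For a real function $c$ on a compact subset of $\cO$ we write $|c|_*:=\sup|c|+{\rm Lip}(c)$, the Lipschitz constant being Euclidean. This norm is submultiplicative. We set $D_k:=-\ii\pa_{\theta_k}$ and $\cD:=\sum_k\om_kD_k$. Constants $C$ may depend on $d$, $\cO$ and $f$, but never on $\delta$, on the parameter $\gamma$ below, or on the step of the iteration.

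\section{Spaces of functions and matrices}\label{sec2}

All Fourier coefficients in this section are \emph{real} Lipschitz functions of $\om$, defined on a given compact subset of $\cO$.

\subsection{Functions}
For $\s>0$ let ${\cal W}_\s$ be the Banach algebra of series $u(\theta)=\sum_\ell u_\ell e^{\ii\ell\cdot\theta}$ with
$$
\|u\|_\s:=\sum_\ell\la\ell\ra e^{\s|\ell|}|u_\ell|_*<\infty .
$$
The conjugate $\bar u$ has coefficients $u_{-\ell}$. We identify $u$ with the function $u(\theta+\kappa x)$ of $(\theta,x)$. We say that $u$ has \emph{charge} $p$ if $u_\ell=0$ whenever $q(\ell)\ne p$.

\subsection{Matrices}
We use two index sets. The first is ${\cal J}:=\Z\times\{\pm1\}$. It labels the Fourier coefficients in $x$ of a pair $(w,w')$: the index $(j,+1)$ refers to $w$ and $(j,-1)$ to $w'$. The second is
$$
{\cal I}:={\cal I}^\bot\cup\{\vartheta_1,\dots,\vartheta_d,y_1,\dots,y_d\},\qquad
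{\cal I}^\bot:=\{(j,\vs)\in{\cal J}:\ \vs j\notin\{0,\dots,d-1\}\}.
$$
The indices $\vartheta_k,y_k$ are called tangential, and those of ${\cal I}^\bot$ normal. For $a=(j,\vs)$ put $j(a):=j$, $\vs(a):=\vs$ and $a^*:=(-j,-\vs)$. For tangential $a$ put $j(a)=\vs(a):=0$ and $a^*:=a$. Let $e(a):=-1$ if $a$ is one of the $\vartheta_k$, and $e(a):=1$ otherwise.

A triple $(\ell,a,c)$ is \emph{admissible} if
\begin{equation}\label{adm}
j(a)-j(c)=\kappa\cdot\ell,\qquad \vs(a)-\vs(c)=q(\ell).
\end{equation}
By a \emph{matrix} we mean a family $A=(A_{ac}(\ell))$ which vanishes on non-admissible triples, where each of $a,c$ ranges over ${\cal J}$ or ${\cal I}$. Matrices are multiplied as the operators $A(\theta)=\sum_\ell A(\ell)e^{\ii\ell\cdot\theta}$. The expressions $D_kA$ and $\cD A$ denote derivatives of $A(\theta)$. A matrix is \emph{even} (sign $+$) or \emph{odd} (sign $-$) if
$$
A_{a^*c^*}(-\ell)=\pm\,e(a)e(c)A_{ac}(\ell).
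$$
Parities multiply under products, and $D_k$, $\cD$ reverse them.

A \emph{vector} is a matrix with a single column, of the same kind as $y_k$. The even vectors indexed by ${\cal J}$ are exactly the pairs $\bV=(V,\bar V)$ with $V$ of charge $1$.

A row $a=(j,\vs)$ is called \emph{far} for $\ell$ if $|j|>|\ell|+d$. In such a row the only possible admissible column is $(j-\kappa\cdot\ell,\vs-q(\ell))$. We denote the corresponding entry by $A(\ell;j,\vs)$, and set it equal to $0$ if there is no such column. We consider matrices for which the limits $A^\pm(\ell;\vs):=\lim_{j\to\pm\infty}A(\ell;j,\vs)$ exist, and define
$$
S_A(\ell):=\sup_{a,c}|A_{ac}(\ell)|_*,\qquad
T_A(\ell):=\sup_{|j|>|\ell|+d,\ \vs}|j|\,\big|A(\ell;j,\vs)-A^{{\rm sgn}\,j}(\ell;\vs)\big|_*,
$$
\begin{equation}\label{norm}
\|A\|_\s:=\sum_\ell e^{\s|\ell|}\big(\la\ell\ra S_A(\ell)+T_A(\ell)\big).
\end{equation}
Thus $T_A$ measures a one smoothing remainder. It vanishes for vectors, for matrices having only tangential columns, and for multiplication operators. In particular $\|\bV\|_\s=2\|V\|_\s$.

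\begin{lemma}[Products]\label{lem:alg}
The matrices with finite norm \eqref{norm} form a Banach space, and
$$
\|AA'\|_\s\le C\|A\|_\s\|A'\|_\s,\qquad \|D_kA\|_{\s-\rho}\le C\rho^{-1}\|A\|_\s\quad(0<\rho<\s).
$$
For real $\theta$ and any $s\in\R$, the operator $A(\theta)$ is bounded between the $\ell^2$ spaces with weights $\max(1,|j(a)|)^s$, uniformly in $\theta$.
\end{lemma}

\begin{proof}
For fixed $\ell$, each row and each column of $A(\ell)$ has at most $2d+2$ nonzero entries, and these shift $j$ by at most $|\ell|$. This gives the last statement, and also
$$
S_{AA'}(\ell)\le C\sum_{\ell_1+\ell_2=\ell}S_A(\ell_1)S_{A'}(\ell_2).
$$
Consider the contribution of one pair $(\ell_1,\ell_2)$ to a far row $(j,\vs)$ of $AA'$, minus its limit as $j\to\pm\infty$. If $|j|>2(|\ell_1|+|\ell_2|+d)$, the contribution is $A(\ell_1;j,\vs)A'(\ell_2;j',\vs')$, where $j'=j-\kappa\cdot\ell_1$ has the sign of $j$ and $|j'|\ge|j|/2$. Then $|j|$ times the difference is at most $T_A(\ell_1)S_{A'}(\ell_2)+2S_A(\ell_1)T_{A'}(\ell_2)$. For the other $j$ it is at most $C\la\ell_1\ra\la\ell_2\ra S_A(\ell_1)S_{A'}(\ell_2)$. Summation gives the product estimate. Completeness and the Cauchy estimate are immediate.
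\end{proof}

We will also use the odd diagonal matrices $\vs$ and $n$, with entries $\vs(a)$ and
$$
n(a):=\vs(a)|j(a)|-j(a).
$$
The matrix $n$ is unbounded. Identities involving it are understood entry by entry, and the series that occur converge absolutely because $n$ grows only linearly. If $(\ell,a,c)$ is admissible and $a=(j,\vs)$ is far, then
\begin{equation}\label{ndiff}
\begin{cases}
n(a)-n(c)=(\vs\,{\rm sgn}\,j-1)\,\kappa\cdot\ell&\text{if }q(\ell)=0,\\
|n(a)-n(c)|\ge2(|j|-|\ell|)&\text{if }q(\ell)\ne0 .
\end{cases}
\end{equation}
Indeed, in the second case $c=(j',-\vs)$ and $n(a)-n(c)=\vs(|j|+|j'|)-(j-j')$.

\section{Setup and the linearized Szeg\H o equation}\label{sec3}

\subsection{Equations for the torus and its frame}
The substitution $u(t,x)=\e v(\delta t,x-t)$ turns \eqref{HW} into
\begin{equation}\label{slow}
\ii\pa_\tau v=\delta^{-1}(|D|-D)v+g(|v|^2)v,\qquad g(y):=\delta^{-1}f(\e^2y).
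\end{equation}
The function $g$ is analytic on a disc of radius of order $1/|\delta|$, and $g(y)=y+O(\delta)$ on bounded sets. A function $v=V(\theta-\om\tau+\kappa x)$, with $V$ of charge $1$, solves \eqref{slow} if
$$
\cF(\bV):=\cD\bV-\delta^{-1}n\bV-\cN(\bV)=0,\qquad
\cN(\bV):=\big(g(|V|^2)V,\,-g(|V|^2)\bar V\big).
$$
The map $\cF$ sends even vectors to odd vectors. The differential of $\cN$ at $\bV$ is the odd matrix $B(\bV)$ of multiplication by
$$
\begin{pmatrix}g+g'|V|^2&g'V^2\\-g'\bar V^2&-g-g'|V|^2\end{pmatrix},
\qquad g,g'\text{ evaluated at }|V|^2 .
$$
We write $\cN_0$, $B_0$ for the same objects with $g(y)=y$. If $\bV$ and $\bV+\bW$ lie in a fixed bounded set and $\delta$ is small, expansion in power series gives
\begin{equation}\label{nonlin}
\begin{gathered}
\|\cN(\bV)-\cN_0(\bV)\|_\s+\|B(\bV)-B_0(\bV)\|_\s\le C|\delta|,\qquad
\|B(\bV+\bW)-B(\bV)\|_\s\le C\|\bW\|_\s,\\
\|\cN(\bV+\bW)-\cN(\bV)-B(\bV)\bW\|_\s\le C\|\bW\|_\s^2 .
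\end{gathered}
\end{equation}

A \emph{normal form} is a $\theta$-independent matrix on ${\cal I}\times{\cal I}$ of the form
$$
\bN=\delta^{-1}n+2Q\vs+r+J .
$$
Here $r={\rm diag}(r_a)$ is odd and vanishes on the tangential indices, and the only nonzero entries of $J$ are $J_{\vartheta_ky_k}=1$. The matrix $\bN$ is odd. Its diagonal entries are denoted by $\mu_a$. The norm of $r$ does not depend on $\s$ and is written $\|r\|$. It is finite precisely when the $r_a$ are bounded and the expansion \eqref{expansion} holds, both in the norm $|\cdot|_*$.

For a matrix $M$ on ${\cal J}\times{\cal I}$ we define
\begin{equation}\label{defE}
\cE(\bV,M,\bN):=\cD M-\big(\delta^{-1}n+B(\bV)\big)M+M\bN .
\end{equation}
This is the error made in conjugating the linearized equation to $\bN$ by $M$. If the column $\vartheta_k$ of $M$ is $D_k\bV$, the chain rule shows that
\begin{equation}\label{thetacol}
\text{the column $\vartheta_k$ of $\cE(\bV,M,\bN)$ is $D_k\cF(\bV)$.}
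\end{equation}

\subsection{The Szeg\H o tori}
We need the following results of G\'erard and Grellier. The numbers $s_k$ are the interlaced singular values of their two Hankel operators, and the $\theta_k$ agree with their angles up to signs.

\begin{theorem}[\cite{GG2,GG4}; action-angle variables]\label{thm:GG}
Let $\om\in\Xi_d$ and $\theta\in\T^d$.

\noindent$(i)$ The matrix ${\cal C}(z)$ in \eqref{formula} is invertible for $|z|\le1$.

\noindent$(ii)$ The function $U_\om(\theta-\om t+\kappa x)$ solves \eqref{Sz}, and its squared $L^2$ norm is $Q=\om\cdot m$.

\noindent$(iii)$ The map $(\om,\theta)\mapsto U=U_\om(\theta+\kappa\,\cdot)\in L^2_+$ is injective, and
$$
{\rm Im}\la\pa_{\om_k}U,\pa_{\theta_{k'}}U\ra=\tfrac12(-1)^k\delta_{kk'},\qquad
{\rm Im}\la\pa_{\theta_k}U,\pa_{\theta_{k'}}U\ra={\rm Im}\la\pa_{\om_k}U,\pa_{\om_{k'}}U\ra=0 .
$$
\end{theorem}

By Cramer's rule, $U=\fa(z)/\fb(z)$ with $z=e^{\ii x}$, where $\fa$ and $\fb(z):=\det{\cal C}(z)/\det{\cal C}(0)$ are polynomials and
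\begin{equation}\label{deg}
\deg\fa\le\lfloor(d-1)/2\rfloor,\qquad\deg\fb\le\lfloor d/2\rfloor,\qquad\fb(0)=1 .
\end{equation}
Moreover $\fb$ has no zero in the closed unit disc. On the unit circle we define
$$
\Phi:=\bar\fb^2/\fb^2,\qquad F:=z^d\Phi .
$$
Like $U$, the function $\Phi$ depends on $(\theta,x)$ only through $\theta+\kappa x$. Adding a constant $\alpha$ to all the $\theta_k$ multiplies ${\cal C}$ by $e^{-\ii\alpha}$, and changing $(\theta,x)$ into $(-\theta,-x)$ conjugates it. Hence $U$ has charge $1$, $\Phi$ has charge $0$, and both have real Fourier coefficients. They are real analytic in $(\theta,\om)$. We fix $\s>0$ once and for all such that
$$
U,\ \pa_{\om_k}U,\ \Phi\in{\cal W}_{4\s}\quad\text{on }\cO .
$$

\begin{lemma}[Floquet solutions]\label{lem:floquet}
Let ${\cal T}:=\{p/\fb^2:\ p\text{ a polynomial of degree}\le d-1\}$.

\noindent$(i)$ The functions $\pa_{\theta_k}U$, $\pa_{\om_k}U$ form a real basis of ${\cal T}$, and $L^2_+={\cal T}\oplus FL^2_+$ orthogonally.

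\noindent$(ii)$ If $w\in FL^2_+$, then $\Pi(|U|^2w)=|U|^2w$ and $\Pi(U^2\bar w)=0$.

\noindent$(iii)$ $\cD\Phi=2(|U|^2-Q)\Phi$.
\end{lemma}

\begin{proof}
$(i)$ By \eqref{deg}, the $2d$ derivatives of $\fa/\fb$ belong to ${\cal T}$. They are independent over $\R$ by Theorem \ref{thm:GG}$(iii)$, and ${\cal T}$ has complex dimension $d$.

Since $z^d\bar\fb^2$ is a polynomial, $F$ is a finite Blaschke product. Its winding number is $d$, so $FL^2_+$ has codimension $d$ in $L^2_+$. For $\xi=p/\fb^2\in{\cal T}$ one has $\bar\xi F=z^d\bar p/\fb^2\in zL^2_+$. Hence ${\cal T}\perp FL^2_+$.

$(ii)$ By \eqref{deg}, both $\bar UF=z^d\bar\fa\bar\fb/\fb^2$ and $\bar U^2F=z^d\bar\fa^2/\fb^2$ are bounded functions in $zL^2_+$. So $|U|^2w\in L^2_+$ and $\bar U^2w\in zL^2_+$.

$(iii)$ Evaluate all objects at $\theta-\om t$ and consider the linearized equation
$$
\ii\pa_tw=\Pi(2|U|^2w+U^2\bar w).
$$
Its flow on $L^2_+$ preserves ${\rm Im}\la\cdot,\cdot\ra$. The solutions $\pa_{\theta_k}U$ and $\pa_{\om_k}U-t\pa_{\theta_k}U$ span ${\cal T}$ at each time. As ${\cal T}$ is a complex subspace, its symplectic orthogonal is $FL^2_+$. Therefore the solution with $w(0)=F$ has the form $w=F\zeta$, with $\zeta(t)\in L^2_+$ and $\zeta(0)=1$.

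By $(ii)$, $\ii\pa_tw=2|U|^2w$. At $t=0$ this says
$$
\ii\pa_t\zeta=2|U|^2-\ii\bar F\pa_tF .
$$
The left side is in $L^2_+$, and the right side is real because $|F|=1$. So both are constant in $x$. The function $\bar F\pa_tF=2(\pa_t\bar\fb/\bar\fb-\pa_t\fb/\fb)$ has zero mean, since $\fb(0)=1$. The constant is thus $2Q$. As $\ii\pa_t=\cD$ and $\theta$ is arbitrary, $(iii)$ follows.
\end{proof}

\subsection{The Floquet frame}
Let $\bU:=(U,\bar U)$. Let $P$ be the projection onto the indices $a\in{\cal J}$ with $n(a)=0$, that is, $\vs j\ge0$. The Szeg\H o equation reads
\begin{equation}\label{SzU}
\cD\bU=P\cN_0(\bU),\qquad n\bU=0 .
\end{equation}
Let $B^{\rm res}$ be obtained from $B_0(\bU)$ by keeping only the entries with $n(a)=n(c)$. On the range of $P$ it equals $PB_0(\bU)P$. The nonzero values of $n$ are simple, and the mean of $|U|^2$ in $x$ is $Q$. Hence $B^{\rm res}=2Q\vs$ on the kernel of $P$.

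Define a matrix $M^S$ on ${\cal J}\times{\cal I}$ by its columns:
$$
\begin{array}{c|c|c|c|c}
\vartheta_k&y_k&(j,+1),\ j\ge d&(j,-1),\ j\le-d&c=(j,\vs),\ \vs j<0\\ \hline
D_k\bU&\pa_{\om_k}\bU&(\Phi e^{\ii jx},0)&(0,\bar\Phi e^{\ii jx})&\text{the unit vector at }c
\end{array}
$$

\begin{proposition}[Frame of the averaged equation]\label{prop:frame}
The matrix $M^S$ is even and invertible, with $\|M^S\|_{3\s}+\|(M^S)^{-1}\|_{3\s}\le C$. Moreover
\begin{equation}\label{frameeq}
nM^S=M^Sn,\qquad\cD M^S-B^{\rm res}M^S+M^S(2Q\vs+J)=0 .
\end{equation}
\end{proposition}

\begin{proof}
The columns of the first four kinds lie in the range of $P$, which gives the first identity. For the tangential columns, the second identity is obtained by applying $D_k$ and $\pa_{\om_k}$ to \eqref{SzU}. For the third and fourth kinds it is Lemma \ref{lem:floquet}$(ii)$--$(iii)$ and its complex conjugate. For the last kind it says $B^{\rm res}=2Q\vs$.

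Admissibility and parity follow from the charges and the reality of the coefficients of $U$ and $\Phi$. On each half-line of far rows the entries do not depend on $j$. So $T_{M^S}=0$ and the norm is finite.

By Lemma \ref{lem:floquet}$(i)$, $M^S(\theta)$ is an isomorphism from $\ell^2({\cal I})$ onto $L^2\times L^2$. Its inverse is explicit. The normal columns are orthonormal and orthogonal to the tangential ones, so the normal rows of the inverse are the scalar products with them. For the tangential rows let
$$
\varpi\big((w,w'),(v,v')\big):=\frac1{2\pi}\int_\T(wv'-w'v)\,dx .
$$
By Theorem \ref{thm:GG}$(iii)$ and Lemma \ref{lem:floquet}$(i)$, the row $y_k$ is $(-1)^k\varpi(\,\cdot\,,D_k\bU)$ and the row $\vartheta_k$ is $(-1)^k\varpi(\pa_{\om_k}\bU,\,\cdot\,)$. Up to signs, the entries of the inverse are therefore $0$, $1$, or Fourier coefficients of $\Phi$, $D_kU$, $\pa_{\om_k}U$. They are again independent of $j$ on each half-line of far rows, and the bound follows.
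\end{proof}

\section{KAM theorem}\label{sec4}

We now restate the result in the setting of Section \ref{sec3}.

\begin{theorem}\label{KAM}
There exist $b,c_0,C>0$ with the following property. If $0<\gamma<1$ and $0<|\delta|\le c_0\gamma^b$, there is a compact set $\cO_\infty\subset\cO$ with
\begin{equation}\label{meas}
\meas(\cO\setminus\cO_\infty)\le C\gamma^{1/2},
\end{equation}
and on $\cO_\infty$ there are an even vector $\bV$, an even invertible matrix $M$ and a normal form $\bN$ such that
$$
\cF(\bV)=0,\qquad\cE(\bV,M,\bN)=0,
$$
$$
\|\bV-\bU\|_\s+\|r\|\le C\gamma^{-b}|\delta|,\qquad\|M\|_\s+\|M^{-1}\|_\s\le C .
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\gamma:=|\delta|^{1/(2b)}$. Then $\gamma^{-b}|\delta|\le C\e$ and $\gamma^{1/2}\le C\e^{1/(2b)}$. Let $\cO_\e$ be $\cO_\infty$ minus the null set on which $\kappa+\delta\om$ is rationally dependent. Undoing the substitution which led to \eqref{slow} gives \eqref{sol}.

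The map $\theta\mapsto V_\om(\theta+\kappa\,\cdot)$ is $C^1$-close to the corresponding map for $U_\om$, uniformly on $\cO$. The latter is an embedding by Theorem \ref{thm:GG}$(iii)$, hence so is the former.

The linearization of \eqref{slow}, written for ${\bf w}=(w,\bar w)$, is $\ii\pa_\tau{\bf w}=(\delta^{-1}n+B(\bV)){\bf w}$, with $B(\bV)$ evaluated at $\theta-\om\tau$. Since $\cE=0$, the substitution ${\bf w}=M(\theta-\om\tau)\eta$ turns it into $\ii\pa_\tau\eta=\bN\eta$, that is,
$$
\ii\pa_\tau\eta_{\vartheta_k}=\eta_{y_k},\qquad\pa_\tau\eta_{y_k}=0,\qquad\ii\pa_\tau\eta_a=\mu_a\eta_a\quad(a\in{\cal I}^\bot).
$$
The $\mu_a$ are real. By Lemma \ref{lem:alg}, $M$ and $M^{-1}$ are bounded on every Sobolev space, uniformly in time. This is linear stability.
\end{proof}

We call a triple $(\bV,M,\bN)$ \emph{adapted} if $\bV$ is an even vector, $M$ is an even invertible matrix whose columns $\vartheta_k$ are the $D_k\bV$, and $\bN$ is a normal form. To prove Theorem \ref{KAM} we construct an adapted triple with errors $O(\delta)$ and improve it by a Newton scheme.

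\section{Reduction of the linearized operator. Part 1}\label{sec5}

The first step removes the terms which oscillate at the fast frequencies. It involves no small divisors.

\begin{proposition}[Approximate solution]\label{prop:init}
For $\delta$ small there is an adapted triple $(\bV_0,M_0,\bN_0)$ on $\cO$, with $r=0$, such that $\|M_0\|_{2\s}+\|M_0^{-1}\|_{2\s}\le C$ and
$$
\|\bV_0-\bU\|_{2\s}+\|\cF(\bV_0)\|_{2\s}+\|\cE(\bV_0,M_0,\bN_0)\|_{2\s}\le C|\delta| .
$$
\end{proposition}

\begin{proof}
Let $n^{-1}$ be the inverse of $n$ on the kernel of $P$, extended by zero. Set
$$
\bV_0:=\bU-\delta\,n^{-1}\cN_0(\bU).
$$
This vector is even, and $\|\bV_0-\bU\|_{4\s}\le C|\delta|$. By \eqref{SzU},
$$
\cF(\bV_0)=-\delta\,\cD\,n^{-1}\cN_0(\bU)+\cN_0(\bU)-\cN(\bV_0).
$$
So $\|\cF(\bV_0)\|_{3\s}\le C|\delta|$ by \eqref{nonlin}.

Write $B^0:=B_0(\bU)$ and define the even matrix $\chi$ by
$$
\chi_{ac}(\ell):=-\frac{\delta\,B^0_{ac}(\ell)}{n(a)-n(c)}\quad\text{if }n(a)\ne n(c),\qquad\chi_{ac}(\ell):=0\quad\text{otherwise}.
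$$
Then $\delta^{-1}(n\chi-\chi n)=B^{\rm res}-B^0$ and $S_\chi\le|\delta|S_{B^0}$.

We estimate $T_\chi$ by \eqref{ndiff}. If $q(\ell)=0$, the far entries of $\chi$ and of $B^{\rm res}$ are constant on each half-line. If $q(\ell)\ne0$, those of $B^{\rm res}$ vanish, and those of $\chi$ are bounded by $|\delta|S_{B^0}(\ell)/(|j|-|\ell|)$. In both cases $T_\chi(\ell)\le C|\delta|\la\ell\ra S_{B^0}(\ell)$. Thus
$$
\|\chi\|_{4\s}\le C|\delta|,\qquad\|B^{\rm res}\|_{4\s}\le C .
$$

Let $\widetilde M:=({\rm Id}+\chi)M^S$ and $\bN_0:=\delta^{-1}n+2Q\vs+J$. By \eqref{frameeq},
$$
\cE(\bV_0,\widetilde M,\bN_0)=\big(\cD\chi-B^0\chi+\chi B^{\rm res}\big)M^S-\big(B(\bV_0)-B^0\big)\widetilde M .
$$
This is $O(\delta)$ in the norm $\|\cdot\|_{3\s}$.

Finally, let $M_0=\widetilde M+Z$ be obtained by replacing the columns $\vartheta_k$ of $\widetilde M$ by $D_k\bV_0$. Then $\|Z\|_{3\s}+\|M_0-M^S\|_{3\s}\le C|\delta|$, so $M_0$ is invertible by a Neumann series. By \eqref{thetacol}, the columns $\vartheta_k$ of the new error are the $D_k\cF(\bV_0)$. The other columns are changed only by those of $ZJ$. All these terms are $O(\delta)$ in the norm $\|\cdot\|_{2\s}$.
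\end{proof}

\section{Reduction of the linearized operator. Part 2}\label{sec6}

In this section $|\delta|\le1$, and $\bN$ is a normal form with $\|r\|\le1/4$, defined on a compact set $\cO'\subset\cO$.

\subsection{The divisors}
For an admissible triple with $a,c\in{\cal I}$ and $\ell\ne0$ we set
$$
\Delta=\Delta(\ell,a,c):=\om\cdot\ell-\mu_a+\mu_c .
$$
If $q(\ell)=0$ we also set
$$
\Delta^\pm(\ell;\vs):=\om\cdot\ell-\delta^{-1}(\pm\vs-1)\,\kappa\cdot\ell .
$$

\begin{lemma}[Transversality and asymptotics]\label{lem:div}
There is $C_1\ge2(d+1)$ such that the following holds, with $j:=j(a)$.

\noindent$(i)$ ${\rm Lip}(\Delta)\le C\la\ell\ra$ and $\meas\{\om\in\cO':|\Delta|<\lambda\}\le C\lambda$ for all $\lambda>0$. The same is true for $\Delta^\pm$.

\noindent$(ii)$ If $q(\ell)\ne0$ and $|j|\ge C_1\la\ell\ra$, then $|\Delta|\ge|j|$.

\noindent$(iii)$ If $q(\ell)=0$ and $|j|\ge C_1\la\ell\ra$, then $|\Delta-\Delta^{{\rm sgn}\,j}(\ell;\vs(a))|_*\le1/|j|$.
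\end{lemma}

\begin{proof}
Since $Q=\om\cdot m$, the second relation in \eqref{adm} gives
\begin{equation}\label{divform}
\Delta=\om\cdot\ell'-\delta^{-1}\big(n(a)-n(c)\big)-r_a+r_c,\qquad\ell':=\ell-2q(\ell)m .
\end{equation}
The crucial point is that $\ell'\ne0$. This is clear if $q(\ell)=0$. Otherwise $q(\ell')=q(\ell)(1-2q(m))\ne0$, because $q(m)$ is an integer. Also $|\ell'|\le|\ell|+4d$, since $|q(\ell)|\le2$.

The term containing $\delta^{-1}$ does not depend on $\om$, and ${\rm Lip}(r_a-r_c)\le1/2$. This gives the Lipschitz bound. It also gives $|\Delta(\om)-\Delta(\tilde\om)|\ge\frac12|\om-\tilde\om|$ when $\om-\tilde\om$ is parallel to $\ell'$. Fubini's theorem yields the measure bound. The argument for $\Delta^\pm$ is the same.

Item $(ii)$ follows from \eqref{divform}, \eqref{ndiff} and $|\om\cdot\ell'|\le C\la\ell\ra$.

In the case of $(iii)$, \eqref{ndiff} gives $\Delta-\Delta^{{\rm sgn}\,j}=r_c-r_a$. The indices $a$ and $c$ have the same $\vs$, and $j(c)$ has the sign of $j$ with $|j(c)|\ge|j|/2$. Comparing $r_a$ and $r_c$ with their common limit, we get $|r_c-r_a|_*\le3\|r\|/|j|$.
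\end{proof}

\subsection{Homological equations}
For a matrix $R$ on ${\cal I}\times{\cal I}$, let $R^\vartheta$ be obtained by keeping only the columns $\vartheta_k$. Let $[R]$ be the diagonal matrix with entries $R_{aa}(0)$ for normal $a$, and $0$ for tangential $a$. Note that $\|[R]\|\le\|R\|_{\s'}$ for any $\s'>0$.

\begin{lemma}[Homological equations]\label{lem:hom}
There is $b_1=b_1(d)$ with the following property. Let $0<\gamma'<1$ and $0<\rho<\min(1,\s')$. Assume that on $\cO'$
\begin{equation}\label{Mel}
|\Delta(\ell,a,c)|\ge\gamma'\la\ell\ra^{-2d-4}\qquad\text{for all admissible triples with }\ell\ne0 .
\end{equation}
$(i)$ For each odd vector $G$ indexed by ${\cal I}$ there is an even vector $\eta$ with
$$
\cD\eta-\bN\eta=G,\qquad\|\eta\|_{\s'-\rho}\le C(\gamma'\rho)^{-b_1}\|G\|_{\s'} .
$$
$(ii)$ For each odd matrix $R$ on ${\cal I}\times{\cal I}$ there is an even matrix $Y$ with $Y^\vartheta=0$ and
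$$
\cD Y-\bN Y+Y\bN=R-R^\vartheta-[R],\qquad\|Y\|_{\s'-\rho}\le C(\gamma'\rho)^{-b_1}\|R\|_{\s'} .
$$
\end{lemma}

\begin{proof}
By \eqref{Mel} and Lemma \ref{lem:div}$(i)$,
$$
|1/\Delta|_*\le\Lambda_\ell:=C\gamma'^{-2}\la\ell\ra^{4d+9}.
$$
By Lemma \ref{lem:div}$(iii)$, each $\Delta^\pm$ is a limit of divisors $\Delta$, so the same bound holds for $1/\Delta^\pm$.

$(i)$ For $\ell\ne0$ and admissible entries, define
$$
\eta_a(\ell):=\frac{G_a(\ell)}{\om\cdot\ell-\mu_a}\quad(a\ne\vartheta_1,\dots,\vartheta_d),\qquad
\eta_{\vartheta_k}(\ell):=\frac{G_{\vartheta_k}(\ell)+\eta_{y_k}(\ell)}{\om\cdot\ell}.
$$
The denominators are divisors $\Delta$ with $c$ tangential. For $\ell=0$ only the tangential entries are admissible. The equation in the row $y_k$ reads $G_{y_k}(0)=0$, which holds because $G$ is odd. The equation in the row $\vartheta_k$ is solved by $\eta_{y_k}(0):=-G_{\vartheta_k}(0)$. We set $\eta_{\vartheta_k}(0):=0$. Then $\eta$ is even and $S_\eta(\ell)\le C\Lambda_\ell^2S_G(\ell)$, which gives the estimate.

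$(ii)$ Since $Y^\vartheta=0$, we have $YJ=0$, and the equation decouples into its columns. The columns $y_k$ of $R$ are odd vectors, and we solve for those of $Y$ by $(i)$.

Let $c$ be normal. For $\ell=0$ the only admissible entry is the diagonal one. There the right side vanishes, and we put $Y_{cc}(0):=0$. For $\ell\ne0$ we put
$$
Y_{ac}(\ell):=\frac{R_{ac}(\ell)}{\Delta(\ell,a,c)}\quad(a\ne\vartheta_1,\dots,\vartheta_d),\qquad
Y_{\vartheta_kc}(\ell):=\frac{R_{\vartheta_kc}(\ell)+Y_{y_kc}(\ell)}{\Delta(\ell,\vartheta_k,c)} .
$$
Since $\Delta(-\ell,a^*,c^*)=-\Delta(\ell,a,c)$, the matrix $Y$ is even. Moreover $S_Y(\ell)\le C\Lambda_\ell^2S_R(\ell)$.

It remains to bound $T_Y(\ell)$. The rows with $|j|<C_1\la\ell\ra$ contribute at most $2C_1\la\ell\ra S_Y(\ell)$. Let $|j|\ge C_1\la\ell\ra$.

If $q(\ell)\ne0$, Lemma \ref{lem:div}$(i)$--$(ii)$ gives $|1/\Delta|_*\le C\la\ell\ra/|j|$. So $Y^\pm=0$, and these rows contribute at most $C\la\ell\ra S_R(\ell)$.

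If $q(\ell)=0$, then $Y^\pm=R^\pm/\Delta^\pm$ and
$$
\frac R\Delta-\frac{R^\pm}{\Delta^\pm}=\frac{R-R^\pm}{\Delta}+R^\pm\,\frac{\Delta^\pm-\Delta}{\Delta\,\Delta^\pm}.
$$
By Lemma \ref{lem:div}$(iii)$, these rows contribute at most $\Lambda_\ell T_R(\ell)+\Lambda_\ell^2S_R(\ell)$.

Altogether
$$
\la\ell\ra S_Y(\ell)+T_Y(\ell)\le C\Lambda_\ell^2\big(\la\ell\ra S_R(\ell)+T_R(\ell)\big).
$$
The powers of $\la\ell\ra$ in $\Lambda_\ell^2$ are absorbed by $e^{-\rho|\ell|}$.
\end{proof}

\section{Newton iteration}\label{sec7}

In this section we prove Theorem \ref{KAM}, apart from \eqref{meas}. Set
$$
\s_\nu:=\s(1+2^{-\nu}),\qquad\gamma_\nu:=4^{-\nu}\gamma,\qquad\cO_0:=\cO .
$$
We may assume $\s<1$. Given a normal form $\bN_\nu$ on $\cO_\nu$, we let $\cO_{\nu+1}$ be the compact subset of $\cO_\nu$ on which \eqref{Mel} holds for $\bN_\nu$ with $\gamma'=\gamma_\nu$. Let $K_0$ be a constant, independent of $\delta$, which exceeds by at least $1$ the norms of $\bV_0$, $M_0$, $M_0^{-1}$ in Proposition \ref{prop:init}.

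\begin{lemma}[Newton step]\label{lem:step}
There exist $C_2,b_2\ge1$ such that the following holds, with $L_\nu:=C_2(2^\nu/\gamma)^{b_2}$. Let $(\bV,M,\bN)$ be an adapted triple on $\cO_\nu$ with
\begin{equation}\label{bounds}
\|\bV\|_{\s_\nu},\ \|M\|_{\s_\nu},\ \|M^{-1}\|_{\s_\nu}\le K_0,\qquad\|r\|\le1/4 .
\end{equation}
Put
$$
\beta:=\|\cE(\bV,M,\bN)\|_{\s_\nu},\qquad x:=\beta+\|\cF(\bV)\|_{\s_\nu}^{1/2},
$$
and assume $L_\nu x\le1$. Then there is an adapted triple $(\bV_+,M_+,\bN_+)$ on $\cO_{\nu+1}$ such that, in the norm $\|\cdot\|_{\s_{\nu+1}}$,
$$
\|\bV_+-\bV\|\le L_\nu x^2,\qquad\|M_+^{\pm1}-M^{\pm1}\|\le L_\nu x,\qquad\|r_+-r\|\le L_\nu\beta,
$$
$$
\|\cF(\bV_+)\|\le L_\nu x^3,\qquad\|\cE(\bV_+,M_+,\bN_+)\|\le L_\nu x^2 .
$$
\end{lemma}

\begin{proof}
Let $\s':=(\s_\nu+\s_{\nu+1})/2$. In this proof $L$ denotes quantities of the form $C(2^\nu/\gamma)^{C}$, and $L_\nu$ is chosen at the end to dominate all of them. We abbreviate $\cE:=\cE(\bV,M,\bN)$.

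\smallskip
\noindent{\em Correction of the torus.}
The vector $M^{-1}\cF(\bV)$ is odd. By Lemma \ref{lem:hom}$(i)$ there is an even $\eta$ with
$$
\cD\eta-\bN\eta=-M^{-1}\cF(\bV),\qquad\|\eta\|_{\s'}\le Lx^2 .
$$
Set $\bW:=M\eta$ and $\bV_+:=\bV+\bW$. By \eqref{defE},
$$
\big(\cD-\delta^{-1}n-B(\bV)\big)\bW=\cE\eta+M(\cD\eta-\bN\eta)=\cE\eta-\cF(\bV).
$$
Hence
$$
\cF(\bV_+)=\cE\eta-\big(\cN(\bV+\bW)-\cN(\bV)-B(\bV)\bW\big),
$$
and $\|\cF(\bV_+)\|_{\s'}\le Lx^3$ by \eqref{nonlin}.

\smallskip
\noindent{\em Correction of the frame.}
The matrix $R:=-M^{-1}\cE$ is odd, with $\|R\|_{\s_\nu}\le C\beta$. Let $Y$ be given by Lemma \ref{lem:hom}$(ii)$, so that $\|Y\|_{\s'}\le L\beta$. Define
$$
\bN_+:=\bN+[R],\qquad M':=M({\rm Id}+Y).
$$
Then $\bN_+$ is a normal form, and
$$
\cE(\bV,M',\bN_+)=M\big(\cD Y-\bN Y+Y\bN-R+[R]-RY+Y[R]\big)=-M\big(R^\vartheta+RY-Y[R]\big).
$$
Since $Y^\vartheta=0$, the columns $\vartheta_k$ of $M'$ are still the $D_k\bV$. Let $Z$ have columns $\vartheta_k$ equal to $D_k\bW$ and no others, and set $M_+:=M'+Z$. Then $\|Z\|_{\s_{\nu+1}}\le Lx^2$. The matrix $M_+=M({\rm Id}+Y+M^{-1}Z)$ is even. It is invertible by a Neumann series, and $\|M_+^{\pm1}-M^{\pm1}\|_{\s_{\nu+1}}\le Lx$. So the new triple is adapted.

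\smallskip
\noindent{\em The new error.}
By \eqref{thetacol}, the columns $\vartheta_k$ of $\cE(\bV_+,M_+,\bN_+)$ are the $D_k\cF(\bV_+)$, whose norm at $\s_{\nu+1}$ is at most $Lx^3$. Its other columns are those of
$$
-M\big(RY-Y[R]\big)-\big(B(\bV_+)-B(\bV)\big)M'+ZJ .
$$
By Lemma \ref{lem:alg} and \eqref{nonlin}, this matrix has norm at most $Lx^2$.
\end{proof}

We now iterate, starting from Proposition \ref{prop:init}, for which $\beta_0\le C|\delta|$ and $x_0\le C|\delta|^{1/2}$. As long as Lemma \ref{lem:step} applies, it gives $x_{\nu+1}\le2L_\nu x_\nu^{3/2}$. Therefore the numbers
$$
X_\nu:=(2C_24^{b_2})^2\,(2^\nu/\gamma)^{2b_2}\,x_\nu
$$
satisfy $X_{\nu+1}\le X_\nu^{3/2}$ and $L_\nu x_\nu\le X_\nu$.

Take $b:=4b_2$. Then $X_0^2\le C\gamma^{-b}|\delta|\le Cc_0$. For $c_0$ small we have $X_0\le1/8$, and then $X_\nu\le2^{-\nu}X_0$. The increments of $\bV_\nu$, $M_\nu^{\pm1}$ and $r_\nu$ each sum to at most $2X_0\le1/4$. By induction, \eqref{bounds} and the condition $L_\nu x_\nu\le1$ hold at every step.

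On $\cO_\infty:=\bigcap_\nu\cO_\nu$, the sequences $\bV_\nu$, $M_\nu^{\pm1}$, $r_\nu$ converge in the norm $\|\cdot\|_\s$. Passing to the limit entry by entry gives $\cF(\bV)=0$ and $\cE(\bV,M,\bN)=0$. Finally,
$$
L_\nu x_\nu^2\le X_\nu^2,\qquad L_0\beta_0\le C\gamma^{-b}|\delta|,\qquad L_{\nu+1}\beta_{\nu+1}\le L_{\nu+1}L_\nu x_\nu^2\le X_\nu^2 .
$$
Summing these bounds yields $\|\bV-\bU\|_\s+\|r\|\le C\gamma^{-b}|\delta|$.

\section{Measure estimate}\label{sec8}

The following lemma is where the expansion \eqref{expansion} is needed.

\begin{lemma}\label{lem:meas}
For all $\nu\ge0$, one has $\meas(\cO_\nu\setminus\cO_{\nu+1})\le C\gamma_\nu^{1/2}$.
\end{lemma}

\begin{proof}
Fix $\ell\ne0$ and put $\lambda:=\gamma_\nu\la\ell\ra^{-2d-4}<1$. Let ${\cal R}_\ell$ be the set of $\om\in\cO_\nu$ such that $|\Delta(\ell,a,c)|<\lambda$ for some admissible triple. For $H\ge1$ there are at most $CH$ admissible triples with this $\ell$ and with $|j(a)|\le H$.

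If $q(\ell)\ne0$, Lemma \ref{lem:div}$(ii)$ shows that only the triples with $|j(a)|<C_1\la\ell\ra$ matter. By Lemma \ref{lem:div}$(i)$, $\meas({\cal R}_\ell)\le C\la\ell\ra\lambda$.

If $q(\ell)=0$, we first remove the set on which one of the four functions $\Delta^\pm(\ell;\vs)$ has modulus less than $2\lambda^{1/2}$. Its measure is at most $C\lambda^{1/2}$. Outside it, Lemma \ref{lem:div}$(iii)$ gives
$$
|\Delta|\ge\lambda^{1/2}\ge\lambda\qquad\text{whenever }|j(a)|\ge C_1\la\ell\ra+\lambda^{-1/2}.
$$
The remaining triples exclude a set of measure at most $C(\la\ell\ra+\lambda^{-1/2})\lambda$.

In both cases
$$
\meas({\cal R}_\ell)\le C\la\ell\ra\lambda^{1/2}=C\gamma_\nu^{1/2}\la\ell\ra^{-d-1},
$$
which is summable over $\ell\in\Z^d$.
\end{proof}

Since $\sum_\nu\gamma_\nu^{1/2}=2\gamma^{1/2}$, Lemma \ref{lem:meas} gives \eqref{meas}. This completes the proof of Theorem \ref{KAM}, and hence of Theorem \ref{thm1}.

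\section{Periodic cascades and perturbations of the Szeg\H o equation}\label{sec9}

\subsection{Proof of Theorem \ref{thm2}}
Take $d=3$. For a function $W$ on $\T^3$, let $\widehat W_j(\theta)$ be the Fourier coefficients of $x\mapsto W(\theta+\kappa x)$. Define
$$
{\mathfrak n}(\theta,\om):=\Big(\sum_{j\ne0}|j|^{2s}\,|\widehat{(U_\om)}_j(\theta)|^2\Big)^{1/2}\quad\text{if }s>0,\qquad
{\mathfrak n}(\theta,\om):=|\widehat{(U_\om)}_0(\theta)|\quad\text{if }s<0 .
$$

\noindent{\em Step 1: oscillation of ${\mathfrak n}$ on a Szeg\H o torus.}
This is the instability found in \cite{GG1}. Let $\om=(1+\rho,1,1-\rho)$ with $0<\rho<1$. Inverting the $2\times2$ matrix \eqref{formula} gives
$$
U=\frac{p-s_1s_3e^{\ii(\theta_1+\theta_3-\theta_2)}z}{1-pe^{-\ii\theta_2}z},\qquad
p:=\tfrac12\big(s_1e^{\ii\theta_1}+s_3e^{\ii\theta_3}\big).
$$
At $\theta^+:=(0,0,0)$ and $\theta^-:=(0,0,\pi)$ this becomes
$$
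U=p_\pm+(1-p_\pm^2)\,\frac{z}{1-p_\pm z},\qquad p_\pm:=\tfrac12\big(\sqrt{1+\rho}\pm\sqrt{1-\rho}\,\big).
$$
As $\rho\to0$, we have $p_+\to1$ and $p_-\to0$. If $s<0$, then ${\mathfrak n}(\theta^\pm,\om)=p_\pm$. If $s>0$, then
$$
{\mathfrak n}(\theta^\pm,\om)^2=(1-p_\pm^2)^2\sum_{j\ge1}j^{2s}p_\pm^{2j-2}.
$$
This tends to $1$ at $\theta^-$, and is comparable to $(1-p_+^2)^{1-2s}$ at $\theta^+$. For every $s\ne0,1/2$, the ratio of the two values thus tends to $0$ or to $\infty$.

We can therefore fix $\rho$, a labelling $\{\theta^{\rm lo},\theta^{\rm hi}\}=\{\theta^+,\theta^-\}$ and a number $A>0$ such that
\begin{equation}\label{lohi}
A\,{\mathfrak n}(\theta^{\rm lo},\om)<c,\qquad A\,{\mathfrak n}(\theta^{\rm hi},\om)>K .
\end{equation}
By continuity, \eqref{lohi} holds on a closed ball $\cO\subset\Xi_3$ of positive radius.

\smallskip
\noindent{\em Step 2: rescaling.}
For a large integer $N$ let $\e:=AN^{-1/2-s_+}$, where $s_+:=\max(s,0)$. Apply Theorem \ref{thm1}, choose $\om\in\cO_\e$, and let $u$ be the solution \eqref{sol} with $\theta=\theta^{\rm lo}$. Since the nonlinearity is cubic,
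$$
u_N(t,x):=N^{1/2}u(Nt,Nx)
$$
is again a solution on $\T$. With $V=V_\om$ and $\theta(t):=\theta^{\rm lo}-N(\kappa+\delta\om)t$,
\begin{equation}\label{normN}
\|u_N(t)\|_{H^s}^2=A^2N^{-2s_+}\Big(|\widehat V_0(\theta(t))|^2+N^{2s}\sum_{j\ne0}|j|^{2s}|\widehat V_j(\theta(t))|^2\Big).
\end{equation}
As $N\to\infty$, $V_\om-U_\om$ tends to zero on a fixed complex strip. So the right side of \eqref{normN} equals $A^2{\mathfrak n}(\theta(t),\om)^2+o(1)$, uniformly in $t$ and $\om$.

The function $V$ has charge $1$. Hence $|\widehat V_j(\theta)|$ is invariant under translations of $\theta$ along $(1,1,1)$ and along $\kappa=(0,-1,0)$, and depends only on $\theta_1-\theta_3$. This angle rotates with the nonzero speed $-N\delta(\om_1-\om_3)$. Thus \eqref{normN} is periodic in $t$, and it takes the value corresponding to $\theta^{\rm hi}$ at some time. For $N$ large the theorem follows from \eqref{lohi}. \qed

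\subsection{Proof of Theorem \ref{thm3}}
Delete from ${\cal J}$ and ${\cal I}$ all indices with $n(a)\ne0$, counting deleted entries as zero in the norm \eqref{norm}. Take $g(y):=y+\delta h(y)$, and replace $\cN$ by $P\cN$ and $B$ by $PBP$. Then $n=0$, and $\cF(\bV)=0$ is the equation for the desired torus. The estimates \eqref{nonlin} remain true because $h$ is entire.

By \eqref{SzU}, \eqref{frameeq} and \eqref{nonlin}, the triple $(\bU,M^S,2Q\vs+J)$, restricted to the remaining indices, is adapted and has errors $O(\delta)$. It replaces the triple of Proposition \ref{prop:init}. Sections \ref{sec6}--\ref{sec8} apply without change, since the admissible triples now form a subset of those considered there. So Theorem \ref{KAM} holds in this setting, and we conclude as in Section \ref{sec4}. \qed

\begin{thebibliography}{99}

\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

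\bibitem{BP} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

\bibitem{BBP} M. Berti, L. Biasco, M. Procesi, \emph{KAM theory for the Hamiltonian derivative wave equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{BKM} M. Berti, T. Kappeler, R. Montalto, \emph{Large KAM tori for perturbations of the defocusing NLS equation}, Ast\'erisque 403 (2018).

\bibitem{BKM2} M. Berti, T. Kappeler, R. Montalto, \emph{Large KAM tori for quasi-linear perturbations of KdV}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{Ch} X. Chen, \emph{Infinite cascades for the defocusing cubic half-wave equation on the torus}, arXiv:2609.24930.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).

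\bibitem{EK} L. H. Eliasson, S. Kuksin, \emph{KAM for the nonlinear Schr\"odinger equation}, Ann. of Math. 172 (2010).

\bibitem{GG1} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H o equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{GG2} P. G\'erard, S. Grellier, \emph{Invariant tori for the cubic Szeg\H o equation}, Invent. Math. 187 (2012).

\bibitem{GG3} P. G\'erard, S. Grellier, \emph{Effective integrable dynamics for a certain nonlinear wave equation}, Anal. PDE 5 (2012).

\bibitem{GG4} P. G\'erard, S. Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque 389 (2017).

\bibitem{GLPR} P. G\'erard, E. Lenzmann, O. Pocovnicu, P. Rapha\"el, \emph{A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line}, Ann. PDE 4 (2018).

\bibitem{HP} E. Haus, M. Procesi, \emph{KAM for beating solutions of the quintic NLS}, Comm. Math. Phys. 354 (2017).

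\bibitem{KP} T. Kappeler, J. P\"oschel, \emph{KdV \& KAM}, Springer, 2003.

\bibitem{KLR} J. Krieger, E. Lenzmann, P. Rapha\"el, \emph{Nondispersive solutions to the $L^2$-critical half-wave equation}, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{K} S. Kuksin, \emph{Analysis of Hamiltonian PDEs}, Oxford University Press, 2000.

\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, \emph{KAM theory without action-angle variables}, Nonlinearity 18 (2005).

\bibitem{LV} A. Luque, J. Villanueva, \emph{A KAM theorem without action-angle variables for elliptic lower dimensional tori}, Nonlinearity 24 (2011).

\bibitem{M} J. Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967).

\bibitem{Po} O. Pocovnicu, \emph{First and second order approximations for a nonlinear wave equation}, J. Dynam. Differential Equations 25 (2013).

\bibitem{Y} X. Yuan, \emph{KAM theorem with normal frequencies of finite limit-points for some shallow water equations}, Comm. Pure Appl. Math. 74 (2021).

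\end{thebibliography}

\end{document}
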